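\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\CO}{\mathcal C_{\mathcal O}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\LL}{\mathbb L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Si}{\Sigma}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

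\begin{document}
\title{Unimodular lattices with graph-like bases in TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give graph-like bases for a canonical unimodular lattice in the TQFT of any modular category with a semisimple integral form, and compute them for all simple Lie algebras at roots of unity of prime order. We show that the two evident strengthenings of this result are false. We also prove that the quantum invariants of all quantum group modular categories are algebraic integers, whatever the order of the root of unity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cC$ be a modular category and $V$ its Reshetikhin--Turaev TQFT \cite{T}. The connected $3$-manifolds bounded by a surface $\Si$ span a submodule $\cS(\Si)\subset V(\Si)$ over a ring of algebraic integers, and the mapping class group acts on it. For the $SO(3)$-theory at a root of unity of prime order, $\cS(\Si)$ is a lattice \cite{G}. Gilmer and Masbaum \cite{GM}, extending \cite{GMW}, found bases for this lattice and for its dual $\cS^\sharp(\Si)$. Their bases are \emph{graph-like}: one starts from the graph basis of a lollipop tree, changes basis inside each handle, and rescales. They suggested that such bases should exist for all the integral modular categories of Masbaum and Wenzl \cite{MW}.

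Lattices for Lie algebras of higher rank at prime order were constructed by Chen and Le \cite{CL,C}, but without bases. Qazaqzeh \cite{Q} carried the $SO(3)$ results over to $SU(2)$, and Wang \cite{Wa} treated the categories $SO(p)_2$ in genus one. We know of no bases in higher rank and arbitrary genus.

In this paper we obtain graph-like bases for every modular category with a semisimple integral form. This hypothesis only asks for integral fusion and braiding matrices, that is, for the genus zero case of the conclusion. The lattice in question, denoted $\cL(\Si)$, lies between $\cS(\Si)$ and $\cS^\sharp(\Si)$. To define it, embed $\Si$ as a Heegaard surface in $S^3$ and take the midpoint of the lattices spanned by graphs in the two handlebodies. The main point is that this midpoint does not depend on the embedding. It is unimodular in every genus, and it splits along every separating curve. For $SO(3)$ and a surface without colored points, the lattice of \cite{GM} is the part of $\cL(\Si)$ defined over the cyclotomic field.

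For any simple Lie algebra $\fg$ at a root of unity $\zeta$ of prime order, we compute the basis. Each handle carries the symmetric algebra of $\fg$, taken in the Verlinde category, and its part of degree $k$ is rescaled by $(1-\zeta)^{-k/2}$. The statements are in Section~\ref{sec.thm}.

One would most like graph-like bases for $\cS(\Si)$ itself, for every Lie algebra and every root of unity. This fails in both directions. For each $\fg$ of rank at least two and all large primes, $\cS(\Si)$ has no graph-like basis in genus two (Section~\ref{sec.enlarge}). For $SO(3)$ at composite order, no invariant lattice has a graph-like basis in genus at least four (Section~\ref{sec.prime}). We do not find bases of some other shape for $\cS(\Si)$ in these cases.

The existence of lattices, on the other hand, needs no assumption on the order. We show in Section~\ref{sec.open} that the invariants of all $3$-manifolds are algebraic integers as soon as those of graphs in $S^3$ are. This covers every simple Lie algebra and every root of unity giving a modular category. Integrality was known at prime order \cite{Mu,MR,MW,Le}, for $\mathfrak{sl}_2$ \cite{BCL}, and for integral homology spheres \cite{HL}. As an application of $\cL(\Si)$, we extend the cut number bound of \cite{GM} in Section~\ref{sec.cut}.

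Lollipop trees and the idea of a lollipop lemma come from \cite{GM}. The midpoint is that of the Bruhat--Tits building. An intermediate integral form involving square roots also appears in the core subalgebra of Habiro and Le \cite{HL}.

{\em Notations and Conventions.}
The ground field is $\Qb$. The ring $\cO$ is either the ring $\Zb$ of all algebraic integers or its localization at a maximal ideal. A \emph{lattice} is a finitely generated $\cO$-submodule which spans. Lattices are free, and any two admit bases which differ by a diagonal matrix. Manifolds are compact and oriented. Surfaces are closed and connected, and may carry colored framed points.

We write $\Irr$ for a set of representatives of the simple objects, $d_X$ for their dimensions, $\cD$ for a square root of $\sum d_X^2$, and $\Omega=\sum d_XX$. The twists and the framing anomaly are roots of unity \cite{Va}. They do not affect lattices, so we suppress the anomaly. The Dehn twist about a curve $\gamma$ is $t_\gamma$.

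\section{Integral forms and the definition of $\cL(\Si)$}

\begin{de}
An \emph{integral form} of $\cC$ is an additive $\cO$-linear ribbon subcategory $\CO$ containing $\Irr$, such that $\CO(Y,Z)$ spans $\cC(Y,Z)$ for all its objects and $\CO(\one,\one)=\cO$. It is \emph{semisimple} if each of its objects is isomorphic in $\CO$ to a direct sum of objects of $\Irr$.
\end{de}

Morphisms of $\CO$, and ribbon graphs colored by $\CO$, are called \emph{integral}. Colored points are always colored by objects of $\CO$.

Let $I(M,\Gamma)$ be the invariant of a closed connected $3$-manifold with a colored graph, normalized by $I(S^3)=1$. Surgery on a knot amounts to coloring it with $\Omega/\cD$. If $\partial M=\Si$, we get a vector $[M,\Gamma]\in V(\Si)$, and for any one connected $M$ these vectors span $V(\Si)$. There is a nondegenerate pairing of $V(\Si)$ with $V(-\Si)$ given by
\[ ([M,\Gamma],[M',\Gamma'])=I(M\cup M',\Gamma\cup\Gamma'). \]
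The dual of a submodule $B\subset V(-\Si)$ is denoted $B^\sharp\subset V(\Si)$.

Let $\cS(\Si)$ be the $\cO$-span of all $[M,\Gamma]$ with $M$ connected and $\Gamma$ integral, and put $\cS^\sharp(\Si)=\cS(-\Si)^\sharp$. For a handlebody $H$ with boundary $\Si$, let $K(H)$ be the $\cO$-span of the $[H,\Gamma]$ with $\Gamma$ integral.

The \emph{midpoint} of two lattices in a vector space is
\[ m(A,B)=\sum_{s\in\Qb^\times}\bigl(s^{-1}A\cap sB\bigr). \]

\begin{lem}\label{mid}
If $A$ has basis $e_j$ and $B$ has basis $s_j^{-1}e_j$, then $m(A,B)$ has basis $s_j^{-1/2}e_j$. Moreover:
\begin{enumerate}
\item $m$ is symmetric, $m(A,s^2B)=s\,m(A,B)$, and $m$ commutes with direct sums, tensor products and duals.
\item A linear map sending $A$ into $A'$ and $B$ into $B'$ sends $m(A,B)$ into $m(A',B')$.
\item If $A\subset A'$, $B\subset B'$ and $m(A,B)=m(A',B')$, then $A=A'$ and $B=B'$.
\end{enumerate}
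\end{lem}

\begin{proof}
If $x\in s^{-1}\cO\cap ss_j^{-1}\cO$, then $x^2\in s_j^{-1}\cO$, so $x\in s_j^{-1/2}\cO$. The choice $s=s_j^{1/2}$ attains this bound. This proves the first assertion, and (1) follows. Statement (2) is clear from the definition. For (3), note that the covolume of $m(A,B)$ is the geometric mean of those of $A$ and $B$.
\end{proof}

From now until the end of Section~\ref{sec.enlarge}, the integral form is semisimple, except in Theorem~\ref{allroots}. For $X\in\Irr$, the ring $\CO(X,X)$ lies in $d_X^{-1}\cO$, so it equals $\cO$. Hence all morphism modules are free, and composition pairs $\CO(\one,Y)$ perfectly with $\CO(Y,\one)$. Taking $Y=X\otimes X^*$ shows that $d_X$ is a unit. Thus all trace pairings are perfect.

Let $H$ have genus $g$, and let $Z$ be the tensor product of the colors on $\Si$. Decomposing the strands which cross $g$ meridian disks gives
\[ K(H)=\bigoplus_{Y_1,\dots,Y_g\in\Irr}\CO\bigl(Z,\ Y_1^*\otimes Y_1\otimes\dots\otimes Y_g^*\otimes Y_g\bigr). \]
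The pairing with $K(-H)$ is computed in $\#^g(S^1\times S^2)$. It is the orthogonal sum of the trace pairings multiplied by $\cD^g\prod d_{Y_i}^{-1}$. Therefore
\begin{equation}\label{dualK}
K(-H)^\sharp=\cD^{-g}K(H).
\end{equation}

\begin{de}
For handlebodies $H,H'$ with boundary $\Si$ and $H\cup -H'\cong S^3$, put
\[ \cL(H,H')=m\bigl(K(H),K(-H')^\sharp\bigr)=\cD^{-g/2}\,m\bigl(K(H),K(H')\bigr). \]
\end{de}

Integral graphs in $S^3$ have values in $\cO$, so $K(H)\subset K(-H')^\sharp$. Together with \eqref{dualK} and Lemma~\ref{mid}, this gives
\begin{equation}\label{basic}
K(H)\subset\cL(H,H')=\cL(H',H)=\cL(-H,-H')^\sharp .
\end{equation}

\section{Lollipop trees and adapted bases}\label{sec.tree}

Cut $\Si$ along a separating curve $\gamma$, and cap off each piece with a disk containing a new colored point. Gluing $3$-manifolds along these disks gives the usual isomorphism
\[ V(\Si)=\bigoplus_{X\in\Irr}V(\Si_1;X)\otimes V(\Si_2;X^*). \]
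We write $\pi_X^\gamma$ for the projector onto the summand $X$.

\begin{lem}\label{split}
If $\gamma$ bounds disks cutting $H$ into $H_1,H_2$ and $H'$ into $H_1',H_2'$, then
\[ \cL(H,H')=\bigoplus_{X\in\Irr}\cL(H_1,H_1';X)\otimes\cL(H_2,H_2';X^*). \]
\end{lem}

\begin{proof}
Decomposing the strands which cross the disks gives the same formula for $K(H)$ and for $K(H')$. Now apply Lemma~\ref{mid}(1).
\end{proof}

Let $T$ be a torus with curves $a,b$ meeting once, and let $U,U'$ be the solid tori in which $a$ and $b$, respectively, bound disks. Put one point colored $X\in\Irr$ on $T$, and write $\cL(T;X)=\cL(U,U';X)$.

An \emph{adapted basis} is a basis $e_{X,j}$ of $K(U;X)$ for which there are $s_{X,j}\in\cO$ such that the $s_{X,j}^{-1}e_{X,j}$ form a basis of $\cD^{-1}K(U';X)$. We call the $s_{X,j}$ its \emph{divisors}. Such a basis is found by diagonalizing the matrix of the Hopf pairing of $U$ with $-U'$. By Lemma~\ref{mid}, the vectors $s_{X,j}^{-1/2}e_{X,j}$ form a basis of $\cL(T;X)$. Some mapping class exchanges $U$ and $U'$, so
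\begin{equation}\label{symm}
\text{the valuations of the $s_{X,j}$ are symmetric about that of $\cD$}
\end{equation}
at each maximal ideal. In particular, each divisor divides $\cD^2$.

Now cut $g$ one-holed tori off $\Si$, leaving all colored points on the remaining sphere. For $\mathbf X=(X_1,\dots,X_g)\in\Irr^g$, give the new points of this sphere the colors $X_i^*$. Let $K_0(\mathbf X)$ be the lattice spanned by integral graphs in the ball. Any trivalent tree joining the points gives a basis of $K_0(\mathbf X)$: color its inner edges by $\Irr$ and its vertices by basis elements of the modules of integral morphisms.

Attaching a loop in each handle turns the tree into a \emph{lollipop tree}. Unlike \cite{GM}, we do not require a trunk. A basis of $V(\Si)$ is \emph{graph-like} if, for each curve $\gamma$ dual to an edge of the tree, each basis vector lies in the image of some $\pi_X^\gamma$.

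Let $H$ and $H'$ be obtained by filling all handles with $U$ and with $U'$, respectively. Lemma~\ref{split} gives
\begin{equation}\label{product}
\cL(H,H')=\bigoplus_{\mathbf X}K_0(\mathbf X)\otimes\cL(T;X_1)\otimes\dots\otimes\cL(T;X_g).
\end{equation}
Since $m$ is symmetric, this lattice is unchanged if $U$ and $U'$ are interchanged in \emph{some} of the handles.

\section{Bases for $\cL(\Si)$}\label{sec.thm}

For a colored tree $y$ in the above basis of $K_0(\mathbf X)$ and indices $j_1,\dots,j_g$, define
\begin{equation}\label{basis}
\mathfrak b(y,j_1,\dots,j_g)=(s_{X_1,j_1}\cdots s_{X_g,j_g})^{-1/2}\ y\otimes e_{X_1,j_1}\otimes\dots\otimes e_{X_g,j_g}.
\end{equation}

\begin{thm}\label{main}
Let $\cC$ be a modular category with a semisimple integral form. Then $\cL(\Si)=\cL(H,H')$ is independent of $H$ and $H'$, and the following hold.
\begin{enumerate}
\item The vectors \eqref{basis} form a graph-like basis of $\cL(\Si)$.
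\item A connected cobordism from $\Si$ to $\Si'$ containing an integral graph maps $\cL(\Si)$ into $\cL(\Si')$. In particular, mapping classes act in the basis \eqref{basis} by matrices over $\cO$.
\item The lattice is unimodular, that is, $\cL(\Si)=\cL(-\Si)^\sharp$. One has $\cS(\Si)\subset\cL(\Si)\subset\cS^\sharp(\Si)$.
\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{sec.twist} and~\ref{sec.proof}.

\medskip
{\em The basis for quantum groups.}
Let $\fg$ be a simple Lie algebra with rank $r$, Coxeter number $h_\fg$, Weyl group $W$ and root lattice $Q$. Let $p>h_\fg+1$ be a prime, let $\zeta$ be a primitive $p$-th root of unity, and put
\[ h=1-\zeta,\qquad N=rp-\dim\fg . \]
Let $\cC(\fg,p)$ be the category of tilting modules of $U_\zeta(\fg)$ with weights in $Q$, modulo negligible morphisms. Its simple objects are the Weyl modules $V_\mu$ with $\mu\in Q$ and $\mu+\rho$ in the open fundamental alcove. The adjoint module, again written $\fg$, is one of them. (Smaller primes give no nontrivial category.)

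The $S$-matrix is a multiple of the Fourier transform on $W$-anti-invariant functions on $Q/pQ$. So $\cC(\fg,p)$ is modular, and
\[ \cD^2=\pm\,p^r\prod_{\alpha>0}\bigl(\zeta^{(\alpha,\rho)}-\zeta^{-(\alpha,\rho)}\bigr)^{-2} \]
is a unit times $h^N$; compare \cite{Le}.

Let $\cO$ be localized at a maximal ideal $\fm$ above $p$, and denote reduction modulo $\fm$ by a bar. Lusztig's lattices \cite{Lu} in the $V_\mu$ reduce to modules over the algebraic group $G$ of $\fg$ in characteristic $p$. We use the following facts from tilting theory \cite{GK,AP}:
\begin{itemize}
\item the $V_\mu$ remain simple, and their tensor products are tilting;
\item morphism modules between these tensor products commute with reduction;
\item each $V_\mu$ occurs in them as a direct summand with the same multiplicity in both characteristics.
\end{itemize}
Composition pairings through $V_\mu$ therefore keep their rank on reduction, and are perfect modulo their radicals. Thus Lusztig's lattices define a semisimple integral form. Its reduction $\bar\cC$ is the symmetric category of tilting $G$-modules with weights in $Q$, modulo negligible morphisms.

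The \emph{basic lollipop} $\xi\in K(U;\fg)$ is the core of $U$, colored $\fg$, joined to the boundary by an edge colored $\fg$. Its vertex is an integral lift of the Lie bracket. For $f\in\CO(X,\fg^{\otimes k})$, let $\xi^k(f)\in K(U;X)$ consist of $k$ parallel basic lollipops whose sticks are joined to the colored point through the coupon $f$. Let $S^k\in\bar\cC$ be the image of the symmetrizer $\Sym_k=\sum_{\sigma\in\mathfrak S_k}\sigma$ on $\fg^{\otimes k}$.

\begin{thm}\label{qg}
For $X\in\Irr$ and each $k\ge0$, choose $f_{k,j}\in\CO(X,\fg^{\otimes k})$ such that the $\Sym_k\circ\bar f_{k,j}$ form a basis of $\bar\cC(X,S^k)$. Then the $\xi^k(f_{k,j})$ form an adapted basis, with divisors $h^k$. Thus $\cL(\Si)$ has the basis
\[ h^{-(k_1+\dots+k_g)/2}\ y\otimes\xi^{k_1}(f_{k_1,j_1})\otimes\dots\otimes\xi^{k_g}(f_{k_g,j_g}). \]
\end{thm}

This is proved in Sections~\ref{sec.lolli} and~\ref{sec.span}.

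\begin{rem}\label{remqg}
(i) By \eqref{symm}, $S^k\cong S^{N-k}$ for $0\le k\le N$, and $S^k=0$ for $k>N$. For $k<p$, the object $S^k$ is the image of the ordinary symmetric power of $\fg$. In rank two we have $N<2p$, so all multiplicities can be read off from classical characters.

(ii) Semisimplicity of the form away from $p$ is treated in \cite{MW,C,EG}. There $\cD$ is a unit and nothing is rescaled, so the divisors over $\Zb$ are the same powers of $h$.

(iii) The $f_{k,j}$ can be chosen over $\mathbb Q(\zeta)$. Replacing $(k_1+\dots+k_g)/2$ by its integer part then gives a basis for the invariant lattice of those vectors of $\cL(\Si)$ which are defined over $\mathbb Q(\zeta,i)$.
\end{rem}

\begin{ex}
Let $\fg=\mathfrak{sl}_2$ and $p=2d+1$, so that $\cD$ is a unit times $h^{d-1}$. Let $g_a$ be the lollipop with stick color $2a$ and loop color $a$, and let $z$ be the core of $U$ colored $1$, as in \cite{GM}. The vectors $(2+z)^bg_a$, $0\le b<d-a$, form a basis of $K(U;2a)$.

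By \cite[Theorem 4.3]{GM}, $h^{-a}g_a$ lies in $\cD^{-1}K(U')$. Also $2+z$ acts diagonally on $K(U')$, with eigenvalues divisible by $h^2$. Since $\sum_b(a+2b)=(d-a)(d-1)$, it follows from \eqref{symm} that this basis is adapted, with divisors $h^{a+2b}$.

The exponent of $h^{-1}$ in \eqref{basis} is therefore $\sum b_i+\frac12\sum a_i$. This is the mean of the exponents
\[ \textstyle\sum b_i+\lfloor\frac12(\sum a_i-e)\rfloor\quad\text{and}\quad\sum b_i+\lceil\frac12(\sum a_i+e)\rceil \]
found in \cite{GM} for $\cS(\Si)$ and $\cS^\sharp(\Si)$, where $2e$ is the trunk color. Without colored points $e=0$, and the lattice of \cite{GM} is the one described in Remark~\ref{remqg}(iii).
\end{ex}

{\em Arbitrary roots of unity.}
Tensor products of Lusztig's lattices and their duals define an integral form at every root of unity, because the ribbon structure preserves them \cite{Lu}. This form comes from a ring of cyclotomic integers, but it need not be semisimple. The next theorem thus applies to every modular category of tilting modules of a quantum group.

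\begin{thm}\label{allroots}
Let $\cC$ be a modular category with any integral form. Then $I(M,\Gamma)\in\cO$ for every closed connected $M$ and integral $\Gamma$. If the form comes from the ring of integers of a number field, then $\cS(\Si)$ is a lattice, and $m(\cS(\Si),\cS^\sharp(\Si))$ is a unimodular lattice preserved by the mapping class group.
\end{thm}

\section{The Dehn twist lemma}\label{sec.twist}

Call a curve $\gamma\subset\Si$ \emph{primitive} for $(H,H')$ if it bounds a disk in one of the handlebodies and meets exactly once a curve $\gamma'$ which bounds a disk in the other.

\begin{lem}[Dehn twist lemma]\label{twist}
If $\gamma$ is primitive, then $t_\gamma$ preserves $\cL(H,H')$.
\end{lem}

\begin{proof}
Fix a maximal ideal of $\cO$ and a corresponding absolute value. Let $\|\cdot\|$ be the largest absolute value of a matrix entry, taken in a basis of the relevant lattice $\cL$. This norm is multiplicative under tensor products. It is unchanged by composition with an automorphism of the lattice.

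Let $\tau>0$ be the maximum over $X\in\Irr$ of $\|t_a\|$ on $\cL(T;X)$. A mapping class exchanging $U$ and $U'$ preserves $\cL(T;X)$, so $t_b$ gives the same maximum.

The boundary of a neighborhood of $\gamma\cup\gamma'$ bounds disks in both $H$ and $H'$, and these disks cut off a copy of $(U,U')$. By Lemma~\ref{split},
\begin{equation}\label{le}
\|t_\gamma\|\le\tau\quad\text{for every primitive curve on every surface.}
\end{equation}
Dehn twists act with finite order, so it suffices to prove $\tau\le1$.

Choose $X$ attaining $\tau$. Let $\Si$ have genus two and one colored point, whose color is chosen so that $K_0(X,X)\neq0$. Let $a_i,b_i$ be the standard curves in the two handles. Write $H_{ab}$ for the handlebody in which $a_1$ and $b_2$ bound disks, and define $H_{aa}$, $H_{ba}$, $H_{bb}$ similarly. By \eqref{product} and the remark following it,
\[ \cL(H_{aa},H_{bb})=\cL(H_{ab},H_{ba}), \]
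and on this lattice $\|t_{a_1}t_{a_2}\|\ge\tau^2$.

Let $\gamma$ be the usual curve between the two handles. It meets $b_1$ once, and $\gamma,a_1,a_2$ bound a pair of pants $P$ missing the colored point. Then $\gamma$ is primitive for $(H_{aa},H_{bb})$. Put
\[ \phi=t_\gamma\, t_{a_1}^{-1}t_{a_2}^{-1}. \]
In $H_{ab}$ the curve $a_1$ bounds a disk, so $t_{a_1}$ extends over $H_{ab}$. The union of this disk with $P$ can be pushed to a properly embedded annulus bounded by $\gamma$ and $a_2$. Twisting along that annulus extends $t_\gamma t_{a_2}^{-1}$. Hence $\phi$ extends over $H_{ab}$, and by symmetry over $H_{ba}$.

It follows that $\phi$ preserves $K(H_{ab})$ and $K(H_{ba})$, and so their midpoint. Using \eqref{le}, we get
\[ \tau^2\le\|t_{a_1}t_{a_2}\|=\|\phi^{-1}t_\gamma\|=\|t_\gamma\|\le\tau . \qedhere \]
\end{proof}

\section{Proof that cobordisms preserve $\cL(\Si)$}\label{sec.proof}

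\begin{proof}[Proof of Theorem \ref{main}]
Let $(H,H')$ be the pair in \eqref{product}. A mapping class which becomes trivial when the colored points are forgotten extends over both handlebodies, so it preserves $\cL(H,H')$. The mapping class group is generated by such classes and by the twists about Lickorish's $3g-1$ curves \cite{Li}. These curves are primitive. By Lemma~\ref{twist}, the whole group preserves $\cL(H,H')$.

By Waldhausen's theorem \cite{Wal}, every other pair of handlebodies with union $S^3$ is the image of $(H,H')$ under a mapping class. So $\cL(\Si)$ is well defined. Statement (1) is now \eqref{product}, and unimodularity is \eqref{basic}.

For (2), choose a Heegaard splitting of the cobordism, and push the graph into a collar of the Heegaard surface, except for vertical arcs at the colored points. The cobordism becomes a composite of $1$-handles, mapping cylinders, a product containing an integral graph, and upside-down $1$-handles. Mapping cylinders have been dealt with, and the other pieces are treated as follows.
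\begin{itemize}
\item A $1$-handle acts by $x\mapsto x\otimes[U]$. As $[U]\in\cL(T;\one)$, it preserves $\cL$ by Lemma~\ref{split}.
\item An upside-down $1$-handle acts by the transpose of such a map, so it preserves $\cL$ by unimodularity.
\item A product containing an integral graph preserves the lattice $K$ of each handlebody, so it preserves $\cL$ by Lemma~\ref{mid}(2).
\end{itemize}

Finally, removing a ball from a connected $M$ gives a cobordism from $S^2$, and $[B^3]\in\cL(S^2)$. Hence $\cS(\Si)\subset\cL(\Si)$. The other inclusion in (3) follows by duality.
\end{proof}

\section{The lollipop lemma}\label{sec.lolli}

In this section and the next two, $\cC=\cC(\fg,p)$ and $\cO$ is local. We use the following description of the TQFT \cite{Ly,Ke}. Put $L=\bigoplus_{Y\in\Irr}Y^*\otimes Y$. Then $V(\Si)=\cC(Z,L^{\otimes g})$, and $L$ is a Hopf algebra in $\cC$ whose structure maps are induced by connected cobordisms. The product places graphs in $U$ side by side. We write $\Delta$ for the coproduct and $\varepsilon$ for the counit. The pairing of $U$ with $-U'$ is a Hopf pairing $\omega$ on $L$. With $\Lambda=\Omega/\cD:\one\to L$, the map
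\[ \mathsf S=(\omega\otimes\id)(\id\otimes\Delta\Lambda):L\to L \]
is the action of a mapping class of the one-holed torus.

A choice of lattice in each $\cC(X,L)$, $X\in\Irr$, makes $L$ an object of $\CO$. Let $L_0$, $L_1$ and $\LL$ be the objects given by $K(U;X)$, $\cD^{-1}K(U';X)$ and $\cL(T;X)$. Thus $L_1$ is the $\omega$-dual of $L_0$, and $\LL=m(L_0,L_1)$.

By Theorem~\ref{main}, $\LL$ is a Hopf algebra in $\CO$, the pairing $\omega$ is perfect on it, it contains $\Lambda$, and $\mathsf S$ is an automorphism of it. So $\bar\LL$ is a Hopf algebra in $\bar\cC$ with a nondegenerate Hopf pairing. We regard $\xi$ as a morphism $\fg\to L_0$.

\begin{lem}[Lollipop lemma]\label{lolli}
After multiplying $\xi$ by a unit, the following hold.
\begin{enumerate}
\item The kernel $J$ of $\varepsilon$ on $L_0$ lies in $h^{1/2}\LL$.
\item When $k$ basic lollipops encircle a strand colored $Y$, the resulting morphism $\fg^{\otimes k}\otimes Y\to Y$ is $h^k$ times an integral one, which reduces to
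\[ x_1\otimes\dots\otimes x_k\otimes v\mapsto x_1\cdots x_kv. \]
In particular, $\xi^k(f)\in h^kL_1$ for integral $f$.
\item The morphism $u=h^{-1/2}\xi$ takes values in $\LL$. Its reduction $\bar u$ is primitive, and $\beta=\bar\omega(\bar u\otimes\bar u)$ is a nonzero multiple of the Killing form.
\end{enumerate}
\end{lem}

\begin{proof}
In the quasi-$R$-matrix, the coefficient of $E_\alpha^{(n)}\otimes F_\alpha^{(n)}$ is divisible by $h^n$. The Cartan factor is $\zeta^{(\mu,\nu)}\equiv1-(\mu,\nu)h$ modulo $h^2$. Hence the double braiding on Lusztig's lattices equals $1+hM$, where $M$ is an integral morphism. The reduction of $M$ is $-2$ times the Casimir tensor $\mathsf C=\sum x_i\otimes x^i$.

It follows that $\omega-\varepsilon\otimes\varepsilon$ is divisible by $h$ on $L_0\otimes L_0$. So $J\subset L_0\cap hL_1\subset h^{1/2}\LL$, proving (1).

For (2), first take $k=1$. The term $1$ of the double braiding contributes $\varepsilon\xi\otimes\id_Y$, which vanishes because $\cC(\fg,\one)=0$. The term $hM$ contributes $h$ times a morphism reducing to
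\[ x\otimes v\mapsto\pm2\sum_i\tr(\ad x\,\ad x_i)\,x^iv . \]
The Killing form is nondegenerate since $p>h_\fg$. So this is a nonzero multiple of $xv$, independent of $Y$, and we rescale $\xi$ to make the multiple $1$. For general $k$, compose $k$ such morphisms.

For (3), note that $\xi$ takes values in $J$ and $L_0=\one\oplus J$. The counit axiom shows that $\Delta\xi-\xi\otimes1-1\otimes\xi$ takes values in $J\otimes J\subset h\,\LL\otimes\LL$. Dividing by $h^{1/2}$ shows that $\bar u$ is primitive. The formula for $\beta$ is (2) with $k=1$ and $Y=\fg$.
\end{proof}

\section{Proof that the lollipops span}\label{sec.span}

Let $u^k:\fg^{\otimes k}\to\LL$ be the product of $k$ copies of $u$. We first show that lollipops account for the single vector $\bar\Lambda$.

\begin{lem}\label{poly}
There is a $W$-invariant polynomial $f$ on $Q/pQ$, of degree at most $N$, with $f(\rho)=1$ and $f(\mu+\rho)=0$ for all $V_\mu\in\Irr$ with $\mu\ne0$.
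\end{lem}

\begin{proof}
Since $p>h_\fg$, the prime $p$ divides neither $|W|$ nor the index of $Q$ in the weight lattice. The points $\mu+\rho$ lie in distinct regular $W$-orbits of $Q/pQ$. Let $n$ be the number of positive roots.

The indicator function $\delta$ of $0\in Q/pQ$ is a polynomial of degree $r(p-1)$. Put
\[ F(x)=\sum_{w\in W}(-1)^{\ell(w)}\delta(x-w\rho). \]
By the Weyl denominator formula, $F$ is obtained from a translate of $\delta$ by applying $n$ difference operators. Hence $\deg F\le r(p-1)-n$.

The function $F$ is anti-invariant, so after averaging we may assume that the polynomial $F$ is anti-invariant too. It is then divisible by the product of the $n$ positive coroots. The quotient is invariant and has degree at most $r(p-1)-2n=N$. Among the points $\mu+\rho$, it is nonzero only at $\rho$.
\end{proof}

\begin{lem}\label{integral}
The morphism $\bar\Lambda:\one\to\bar\LL$ factors through $\bar u^N$.
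\end{lem}

\begin{proof}
We use the Harish-Chandra isomorphism in characteristic $p>h_\fg$ \cite[\S9]{J}. It says that for each $W$-invariant polynomial $f$, some $G$-invariant element of the enveloping algebra, of degree at most $\deg f$, acts on modules of highest weight $\mu$ by $f(\mu+\rho)$. The invariant polynomials are generated in degrees at most $h_\fg<p$. In those degrees symmetrization lifts the elements in question to $G$-invariant tensors. Taking products, we obtain such tensors for every $f$.

Apply this to the polynomial of Lemma~\ref{poly}. We get $c_k\in\CO(\one,\fg^{\otimes k})$, $0\le k\le N$, such that $\sum\bar c_k$ acts as $1$ on $\bar V_0$ and as $0$ on the other $\bar V_\mu$. Put
\[ x=\sum_{k=0}^Nh^{N-k}\xi^k(c_k)\in V(T;\one). \]
By Lemma~\ref{lolli}(2), encircling $V_\mu$ with $x$ multiplies it by $h^Nn_\mu$, where $n_0\equiv1$ and $n_\mu\equiv0\pmod\fm$ for $\mu\neq0$.

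An element of $V(T;\one)$ is determined by these encircling scalars, as the $S$-matrix is invertible. Let $E_\mu$ be the element whose scalar is $\cD^2$ on $V_\mu$ and $0$ on the other simple objects. Then $E_0=\Omega$. In general, $E_\mu$ is $d_{V_\mu}$ times the $\Omega$-colored core together with a suitably oriented meridian colored $V_\mu$. Thus $E_\mu\in L_0\cap\cD^2L_1$, and so $E_\mu/\cD\in\LL$. Now
\[ \sum_{k=0}^N h^{(N-k)/2}\,u^kc_k=h^{-N/2}x=\frac{h^{N/2}}{\cD}\sum_\mu n_\mu\frac{E_\mu}{\cD}. \]
The factor $h^{N/2}/\cD$ is a unit. Modulo $\fm\LL$, the left side is $u^Nc_N$ and the right side is a unit times $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qg}]
Let $A\subset\bar\LL$ be the sum of the images of the $\bar u^k$. Since $\bar u$ is primitive, $\bar\Delta(A)\subset A\otimes A$. By Lemma~\ref{integral}, $A$ contains $\bar\Lambda$, so the image of $\bar{\mathsf S}$ lies in $A$. But $\bar{\mathsf S}$ is an automorphism. Hence $A=\bar\LL$.

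A primitive element pairs to zero with the unit and with any product of two elements of the augmentation ideal. The Hopf pairing axioms therefore give
\[ \bar\omega(\bar u^j\otimes\bar u^k)=0\quad(j\ne k),\qquad \bar\omega(\bar u^k\otimes\bar u^k)=\beta^{\otimes k}\circ(\Sym_k\otimes\id). \]
Both $\bar\omega$ and $\beta$ are nondegenerate. So the kernel of the surjection $\bigoplus_k\fg^{\otimes k}\to\bar\LL$ is $\bigoplus_k\ker\Sym_k$, and
\begin{equation}\label{sym}
\bar\LL\cong\bigoplus_kS^k .
\end{equation}
By Nakayama's lemma, the $h^{-k/2}\xi^k(f_{k,j})$ form a basis of $\cL(T;X)$.

The $\xi^k(f_{k,j})$ span a sublattice of $K(U;X)$. By Lemma~\ref{lolli}(2), the $h^{-k}\xi^k(f_{k,j})$ span a sublattice of $\cD^{-1}K(U';X)$. The midpoint of these two sublattices is $\cL(T;X)$, so neither is proper, by Lemma~\ref{mid}(3). Thus the basis is adapted.
\end{proof}

\section{The necessity of enlarging $\cS(\Si)$}\label{sec.enlarge}

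\begin{thm}
Let $\fg$ have rank at least two, and let $\Si$ have genus two and no colored points. For all sufficiently large primes $p$, the lattice $\cS(\Si)$ of $\cC(\fg,p)$ has no graph-like basis.
\end{thm}

\begin{proof}
The idea is that $3$-manifolds see only the form $\beta$ modulo $\fm$, while colors also see the Lie bracket.

Let $\fg\otimes\fg$ act on $\fg$ in $\bar\cC$ by
\[ (x\otimes y)\cdot v=\beta(y,v)x-\beta(x,v)y. \]
This is the action of $\mathfrak{so}(\fg)$. Extend it to tensor products by the Leibniz rule. It commutes with permutations, so by \eqref{sym} it descends to all tensor powers of $\bar\LL$. Call a morphism \emph{orthogonal} if it commutes with this action.

The Hopf algebra maps of $\bar\LL$, the braiding and $\bar\omega$ are orthogonal, since they are built from permutations and $\beta$. The morphism $\bar\Lambda$ lands in $S^N\cong\one$. The action on $S^N$ is an antisymmetric morphism $\fg\otimes\fg\to\one$, hence zero. So $\bar\Lambda$ is orthogonal.

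Next consider $\vartheta=\varepsilon\circ t_a^{\pm1}:\LL\to\one$. We have $\bar\vartheta\bar u=0$. The formula for the twist of a tensor product then gives, in Sweedler's notation,
\[ \bar\vartheta(x\,\bar u)=\pm\textstyle\sum\bar\vartheta(x')\,\bar\omega(x'',\bar u). \]
By induction, $\bar\vartheta\bar u^k$ is a sum of products of copies of $\beta$. So $\bar\vartheta$ is orthogonal.

By Section~\ref{sec.proof}, each generator of $\cS(\Si)$ is obtained from a vector in some $\CO(\one,L_0^{\otimes n})$ by Dehn twists and $2$-handles. These operations are composites of tensor products of the morphisms just listed \cite{Ly,Ke}. By Lemma~\ref{lolli}(1), the initial vector reduces to a multiple of the unit of $\bar\LL^{\otimes n}$. Hence every element of $\cS(\Si)$ reduces to an orthogonal morphism $\one\to\bar\LL\otimes\bar\LL$.

The vector $\Delta\Lambda$ lies in $\cS(\Si)$. Its reduction is a nondegenerate copairing, as $\bar{\mathsf S}$ is invertible. Suppose that $\cS(\Si)$ has a graph-like basis, which we may take to be associated with the standard lollipop tree. Then $(\pi_X\otimes\id)\Delta\Lambda\in\cS(\Si)$ for each $X$, where $\pi_X$ is the isotypic projector of $L$. It follows that $\bar\pi_X$ is orthogonal.

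Apply this to the summand $X=V_{2\theta}$ of $S^2$, where $\theta$ is the highest root. For large $p$, the module $\fg^{\otimes4}$ is semisimple with no negligible summand, so the conclusion holds for actual $G$-modules. That is, $V_{2\theta}\subset S^2\fg$ is stable under $\mathfrak{so}(\fg)$. For large $p$, the traceless part of $S^2\fg$ is irreducible under $\mathfrak{so}(\fg)$, so it equals $V_{2\theta}$.

As the rank is at least two, a Cartan subalgebra $\mathfrak t$ contains an isotropic vector $v\ne0$. Then $v\otimes v$ is traceless, and so lies in $V_{2\theta}$. But $\mathsf C$ acts on $V_{2\theta}$ by $(\theta,\theta)\neq0$, whereas $\mathsf C(v\otimes v)$ has no component in $\mathfrak t\otimes\mathfrak t$. This is a contradiction.
\end{proof}

\section{The necessity of prime order}\label{sec.prime}

Dimensions which are not units obstruct the existence of a semisimple integral form; see also \cite{EG}. They obstruct graph-like bases as well, even on a single surface.

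\begin{prop}\label{unit}
Let $\cC$ be any modular category, and let $\Si$ have genus $g\ge4$ and no colored points. Suppose that some lattice in $V(\Si)$ is preserved by the mapping class group and has a graph-like basis. Then $d_X$ is a unit for every $X\in\Irr$ with $V(T;X)\neq0$.
\end{prop}

\begin{proof}
The lattice is preserved by the $\pi^\gamma_Y$ for each $\gamma$ dual to an edge of the tree. Among these curves are one bounding a subsurface of genus one and one bounding a subsurface of genus two. By invariance, the lattice is preserved by the projectors of all curves of these two types.

Let $\Pi$ be the product of the projectors which give the $g$ sticks the colors
\[ X,\,X^*,\,X,\,X^*,\,\one,\dots,\one. \]
Its image is the tensor product of $\cC(\one,X\otimes X^*\otimes X\otimes X^*)$ with a nonzero vector space. Let $\gamma$ enclose handles $1,2$ and let $\gamma'$ enclose handles $2,3$. On this image, $\pi_\one^\gamma$ and $\pi_\one^{\gamma'}$ act as $d_X^{-1}$ times adjacent cap-cup diagrams. Hence $\pi_\one^\gamma\pi_\one^{\gamma'}\Pi$ has the eigenvalue $d_X^{-2}$. This operator preserves the lattice, so $d_X^{-1}\in\cO$. Since $d_X$ is an algebraic integer, it is a unit.
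\end{proof}

\begin{cor}
Let $n\ge5$ be odd, let $\cO=\Zb$, and let $\Si$ be as in Proposition~\ref{unit}. In the $SO(3)$-theory of order $n$, an invariant lattice in $V(\Si)$ with a graph-like basis exists if and only if $n$ is prime.
\end{cor}

\begin{proof}
For prime $n$, use \cite{GM} or Theorem~\ref{main}. Otherwise let $\ell$ be a prime factor of $n$, and let $X$ be the even color $n/\ell-1$. Then $V(T;X)\ne0$. Up to a unit, $d_X=(1-\zeta_\ell)/(1-\zeta_n)$, where $\zeta_k$ has order $k$. This has positive valuation above $\ell$.
\end{proof}

\section{Lattices at arbitrary roots of unity}\label{sec.open}

Here the integral form is arbitrary. We combine open book decompositions with the observation that the mapping class group normalizes the integral skein algebra. For $SU(2)$, this observation is used in \cite{Ma}.

Call a set \emph{bounded} if it lies in a lattice. If $c\lambda^n\in\cO$ for some $c\neq0$ and all $n\geq 0$, then $\lambda\in\cO$. So an operator with bounded powers has eigenvalues in $\cO$.

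\begin{lem}\label{trace}
Let $\cA\subset\End V(\Si)$ be the $\cO$-algebra spanned by integral graphs in $\Si\times[0,1]$. If $\phi$ is a product of Dehn twists and $x\in\cA$, then $\tr(\phi x)\in\cO$.
\end{lem}

\begin{proof}
Since $\Si\times[0,1]$ is connected, $\cA$ spans $\End V(\Si)$. Choose bases of $V(\Si)$ and $V(-\Si)$ given by integral graphs in complementary handlebodies in $S^3$. The corresponding matrix coefficients of elements of $\cA$ are values of integral graphs in $S^3$. So $\cA$ is bounded.

Conjugation by $\phi$ moves graphs by a diffeomorphism, and so preserves $\cA$. Its eigenvalues therefore lie in $\cO$. These are the ratios $\lambda_i/\lambda_j$ of the eigenvalues $\lambda_1,\dots,\lambda_k$ of $\phi$. Moreover $\det\phi$ is a root of unity, because the eigenvalues of Dehn twists are. Hence
\[ \lambda_i^k=\det\phi\cdot\prod_j(\lambda_i/\lambda_j)\in\cO. \]
Thus $\phi$ is integral over $\cO$, and its powers are bounded. As $(\phi x)^n\in\phi^n\cA$, the powers of $\phi x$ are bounded too.
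\end{proof}

\begin{proof}[Proof of Theorem \ref{allroots}]
The manifold $M$ has an open book decomposition with connected binding \cite{My}. Let $F$ be the page and $\phi$ the monodromy, which is a product of Dehn twists. Each half of the open book is a handlebody. Pushing $\Gamma$ off a spine of one half, we may assume that it lies in the other half $F\times[0,\frac12]$.

Let $\Si$ be $F$ capped off with a disk. Then $M$ is obtained from the mapping torus of $\phi$ on $\Si$ by surgery on the circle swept out by the center of the disk. In our normalization, the invariant of a mapping torus is $\cD$ times a trace. The surgery formula gives, up to a root of unity,
\[ I(M,\Gamma)=\sum_{X\in\Irr}d_X\,\tr\bigl(\phi\,x_\Gamma\mid V(\Si;X)\bigr), \]
where $x_\Gamma\in\cA$ is the operator defined by $\Gamma$. The factors $\cD$ and $\cD^{-1}$ have cancelled. By Lemma~\ref{trace}, the sum lies in $\cO$.

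For any surface $\Si$ bounding a handlebody $H$, it follows that
\[ K(H)\subset\cS(\Si)\subset K(-H)^\sharp. \]
So $\cS(\Si)$ spans and is bounded. Suppose that the form comes from a number field, enlarged to contain $\cD$ and the anomaly. Its ring of integers is Noetherian, so $\cS(\Si)$ is finitely generated. The last assertion follows from Lemma~\ref{mid}.
\end{proof}

\section{Cut numbers}\label{sec.cut}

The cut number $c(M)$ is the largest number of disjoint surfaces in $M$ whose union has connected complement. For $\mathfrak{sl}_2$, the following is \cite[Theorem 15.1]{GM}.

\begin{thm}
Suppose that $\cC$ has a semisimple integral form. For $M$ closed and connected and $\Gamma$ integral, $\cD^{c(M)}$ divides $I(M,\Gamma)$. In particular, for $\cC(\fg,p)$ the invariant is divisible by $h^{c(M)(rp-\dim\fg)/2}$.
\end{thm}

\begin{proof}
Put $c=c(M)$. By Theorem~\ref{allroots}, we may assume $c\ge1$. Let $\langle\ ,\ \rangle$ be the unnormalized TQFT pairing, which is $\cD^{-1}(\ ,\ )$ on a connected surface.

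Cut $M$ along $c$ surfaces transverse to $\Gamma$. This gives a connected manifold $Y$ with boundary components $\Si_1,\dots,\Si_{2c}$. Drill out $2c-1$ arcs missing the graph to get $Y_0$, whose boundary is the connected sum of the $\Si_i$.

If $x_i\in\cL(-\Si_i)$, then $x=x_1\otimes\dots\otimes x_{2c}$ defines an element of $\cL(-\partial Y_0)$, by Lemma~\ref{split}. The drilled tubes serve as the $1$-handles of the boundary connected sum. So by Theorem~\ref{main},
\[ \langle[Y],x\rangle=\cD^{-1}([Y_0],x)\in\cD^{-1}\cO. \]

The vector of a cylinder $\Si\times[0,1]$ is the copairing dual to $\langle\ ,\ \rangle$. By unimodularity it lies in $\cD\,\cL(\Si)\otimes\cL(-\Si)$. Now $M$ is the union of $Y$ and $c$ cylinders. Therefore $I(M,\Gamma)\in\cD\cdot\cD^{c}\cdot\cD^{-1}\cO$.
\end{proof}

\end{document}
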